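\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Graded Coxeter group actions]{Graded Coxeter group actions on hyperplane complements and the Lehrer--Solomon conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\small {\bf Abstract.} We show that for every finite Coxeter group $G$ the cohomology of the complexified hyperplane complement $\M_G$ is, degree by degree, a sum of representations induced from linear characters of centralisers, one for each conjugacy class. This was conjectured by Lehrer and Solomon. We settle the two remaining series $B_n$ and $D_n$, and use published computations for the exceptional groups. The special involutions of Felder and Veselov are exactly the elements whose character is trivial. We also prove the refinement of the conjecture due to Douglass, Pfeiffer and R\"ohrle, and extend the decomposition to all infinite Coxeter groups of finite rank.}

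\bigskip

\section*{Introduction.}

In 1986 Lehrer and Solomon \cite{LS} described the action of the symmetric group on each cohomology group of the configuration space of points in the plane, and conjectured a similar description for all finite Coxeter groups.

Let $G$ be a finite reflection group in a Euclidean space $V$, and let $\M_G$ be the complement of the complexified mirrors in $V\otimes\C$. All homology and cohomology will have complex coefficients. For $w\in G$ denote by $C(w)$ its centraliser and by $r(w)$ the codimension of its fixed space $V^w$. By results of Brieskorn \cite{Br} and Shephard and Todd, the $k$-th Betti number of $\M_G$ is the number of elements with $r(w)=k$. The conjecture lifts this equality to an isomorphism of $G$-modules
\begin{equation}\label{LS}
H^k(\M_G)\cong\bigoplus_{[w]:\ r(w)=k}\Ind_{C(w)}^G(\xi_w),
\end{equation}
where the sum is over conjugacy classes and $\xi_w$ is a suitable one-dimensional character of $C(w)$.

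If the grading is ignored, the module is given by the theorem of Felder and Veselov \cite{FV}:
\begin{equation}\label{FV}
H^*(\M_G)=\sum_{\sigma\in X_G}\bigl(2\Ind_{\langle\sigma\rangle}^G(1)-\rho\bigr).
\end{equation}
Here $\rho$ is the regular representation and $X_G$ is the set of classes of special involutions. The summands in (\ref{FV}) are virtual representations and carry no degree, and the graded structure is posed in \cite{FV} as an open problem. The conjecture of \cite{FV} on the invariant classes was proved in \cite{DPR3}.

The graded traces of individual elements are known from the work of Lehrer \cite{L1,L2} and of Fleischmann and Janiszczak \cite{FJ}. Douglass \cite{Do} decomposed the cohomology in type $B_n$ into induced modules. Douglass, Pfeiffer and R\"ohrle \cite{DPR1,DPR2} refined (\ref{LS}) by relating it to Solomon's descent algebra, and proved the refinement for symmetric and dihedral groups. Together with Bishop they verified it by computer for all groups of rank at most $8$ \cite{BDPR1,BDPR2,BDPR3}. In \cite{BDPR3} they also proposed characters for $B_n$ and $D_n$ which they expected to work in every rank. As far as we know, both series have remained open for $n>8$. The decomposition of the regular representation of $B_n$ found by Douglass and Tomlin \cite{DT}, in answer to a question of Bonnaf\'e, is a different one already for $n=2$ (see \cite{BDPR3}).

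Our main result is that {\it formula (\ref{LS}) holds for all finite Coxeter groups}, and that finiteness is not needed. For any Coxeter group $G$ of finite rank, with $\M_G$ the complement of the mirrors in the complexified Tits cone, we prove that
\begin{equation}\label{inf}
H_k(\M_G)\cong\bigoplus_{[w]:\ r(w)=k}\Ind_{C(w)}^G(\xi_w^{-1}),
\end{equation}
where the sum is now over the classes of elements {\it of finite order}.

For the classical series the characters are explicit. Put $\zeta_k=e^{2\pi i/k}$ and write
$$\xi_w=\delta_w\varphi_w,\qquad \delta_w(g)=\det(g\,|\,V/V^w).$$
If a signed permutation $w$ has $m_k$ positive and $n_k$ negative cycles of length $k$, then its centraliser in $B_n$ is
$$\prod_k\bigl(\langle d_k\rangle\times\{\pm I_k\}\bigr)\wr S_{m_k}\ \times\ \prod_k\langle c_k\rangle\wr S_{n_k},$$
where $d_k$ is a positive $k$-cycle and $c_k$ is a negative one, of order $2k$. We define $\varphi_w$ by the following table, in which $k'$ is the largest odd divisor of $k$. In type $D_n$ this character is then restricted to the centraliser in $D_n$.

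\medskip
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
 & $d_k$ & $-I_k$ & $S_{m_k}$ & $c_k$ & $S_{n_k}$\\
\hline
$B_n$ & $\zeta_k$ & $(-1)^{k-1}$ & trivial & $\zeta_{2k'}$ & sign\\
$D_n$ & $\zeta_k$ & $(-1)^{k-1}$ & trivial & $-\zeta_{2k}$ & sign\\
\hline
\end{tabular}
\end{center}
\medskip

\noindent
The first row is exactly the formula proposed in \cite{BDPR3}, where a formula of the same kind is also proposed for $D_n$. Our contribution for these series is the proof in all ranks.

The link with (\ref{FV}) is that $\xi_w$ is trivial precisely when $w$ is a special involution. So (\ref{LS}) replaces the virtual sum over $X_G$ by a graded direct sum over all classes, in which $X_G$ labels the summands containing an invariant. As corollaries we obtain graded decompositions for the twisted action of \cite{FV} and for the complements in $V\otimes\R^N$, and the refined conjecture of \cite{DPR1,DPR2}.

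The proof starts from a count of fixed chambers, which determines the top cohomology for $B_n$ and $D_n$ through generating series. In logarithmic variables the conjecture for these groups becomes a linear identity. Series of this kind were used for partition and Dowling lattices by Hanlon \cite{Ha}, Sundaram \cite{Su} and Henderson \cite{He}. We then assemble the general case from the irreducible finite parabolic subgroups. For the six exceptional groups, and for the triality of $D_4$, we rely on the computations in \cite{BDPR1,BDPR2,BDPR3}.

\section*{Characters and fixed chambers.}

We recall some facts from \cite{Br,OS,OT}. Consider a finite set of linear hyperplanes in a real vector space $V$. Their intersections, including $V$, are called {\it flats}. The cohomology of the complexified complement is the algebra generated by the forms $\omega_H=d\log\ell_H$, where $H=\ker\ell_H$. Linear symmetries of the arrangement act by permuting these forms. The algebra is the direct sum over all flats $X$ of the spaces
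$$A_X=\mathrm{span}\{\omega_{H_1}\cdots\omega_{H_k}:\ H_1\cap\dots\cap H_k=X\},\qquad k=\codim X.$$
The space $A_X$ depends only on the hyperplanes containing $X$, and its dimension is $(-1)^k\mu(V,X)$, where $\mu$ is the M\"obius function of the lattice of flats. If the arrangement is not empty, the derivation $\partial$ with $\partial\omega_H=1$ makes the algebra an exact complex.

It is convenient to twist by orientations and put
$$E_X=A_X\otimes\det(V/X).$$
If the arrangement in $V/X$ is a product, then $A_X$ and $E_X$ are the tensor products of the corresponding spaces for the factors. Isomorphic factors of $E_X$ are permuted {\it without signs}, since exchanging two factors of rank $r$ gives the sign $(-1)^{r}$ both in $A_X$ and in $\det(V/X)$.

The following fact is known (see \cite{Mo,Bra}). We include a short proof.

\begin{proposition}\label{chambers}
Let $g$ be a linear symmetry of the arrangement of finite order. Then the number of chambers fixed by $g$ equals $\sum_{gX=X}\tr(g|E_X)$. Thus for a finite group of symmetries $\bigoplus_XE_X$ is isomorphic to the permutation representation on the chambers.
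\end{proposition}

{\bf Proof.} For $x\in V^g$ the hyperplanes through $x$ form a $g$-stable arrangement. By the exactness of $\partial$, the sum
$$\sum_{gX=X,\ X\ni x}(-1)^{\codim X}\tr(g|A_X)$$
is $1$ if $x$ lies in a chamber and $0$ otherwise. By averaging, a chamber meets $V^g$ if and only if it is fixed by $g$, and the intersection is then convex and open in $V^g$. Integrating over $V^g$ with respect to the compactly supported Euler characteristic we get
$$\sum_{gX=X}(-1)^{\codim X+\dim X^g}\tr(g|A_X)=(-1)^{\dim V^g}\,\#\{\text{fixed chambers}\}.$$
It remains to note that $\det(g|V/X)=(-1)^{\codim X-\dim V^g+\dim X^g}$. \qed

\section*{The classical series.}

For a finite Coxeter group $P$ in its geometric realisation we write $A(P)$ and $E(P)$ for the spaces attached to the flat $0$. An element of $P$ is {\it elliptic} (or cuspidal) if it fixes no non-zero vector. In type $A$ we use the following classical result.

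\begin{proposition}[Stanley \cite{St}, Lehrer and Solomon \cite{LS}]\label{typeA}
The $S_k$-module $E(A_{k-1})$ is induced from the character $d_k\mapsto\zeta_k$ of $\langle d_k\rangle$.
\end{proposition}

We treat $B_n$ and $D_n$ together, letting the group $B_n$ act on both arrangements. Consider formal power series in variables $a_k,b_k$ of degree $k\ge1$. For $g\in B_n$ let $p_g$ be the monomial with one factor $a_k$ for each positive $k$-cycle and one factor $b_k$ for each negative $k$-cycle. A $B_n$-module $U$ is determined by its characteristic
$$\ch U=\frac1{|B_n|}\sum_{g\in B_n}\tr(g|U)\,p_g$$
(see \cite[Ch.~I, Appendix B]{Mac}). For a module $U$ over a subgroup $K$ we have
\begin{equation}\label{ind}
\ch\Ind_K^{B_n}U=\frac1{|K|}\sum_{g\in K}\tr(g|U)\,p_g.
\end{equation}
In particular, induction from $B_m\times B_n$ to $B_{m+n}$ multiplies characteristics.

Let $\psi_j$ be the substitution $a_k\mapsto a_{jk}$, $b_k\mapsto b_{jk}$, so that $\psi_i\psi_j=\psi_{ij}$. On series without constant term we have the commuting linear operators
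$$O=\sum_{j\ \mathrm{odd}}\frac{\psi_j}j,\qquad O^{-1}=\sum_{j\ \mathrm{odd}}\frac{\mu(j)\psi_j}j,\qquad R=\sum_{i\ge1}\frac{\psi_2^i}{2^i},$$
where $\mu$ is now the arithmetic M\"obius function. Note that $RO=\sum_{j\ \mathrm{even}}\psi_j/j$.

Let $U$ be a $B_k$-module with characteristic $f$. An element of $B_k\wr S_j$ lying over a $j$-cycle, with cycle product $h\in B_k$, has trace $\tr(h|U)$ on $U^{\otimes j}$ and monomial $\psi_jp_h$. So (\ref{ind}) and the cycle index of the symmetric groups give
\begin{equation}\label{sym}
\sum_{m\ge0}\ch\Ind_{B_k\wr S_m}^{B_{km}}U^{\otimes m}=\exp\sum_j\frac{\psi_jf}j=\exp\bigl((1+R)Of\bigr).
\end{equation}
In the same way, twisting by the sign character of $S_m$, for $u=\pm1$ we have
\begin{equation}\label{alt}
\sum_{m\ge0}u^m\ch\Ind_{B_k\wr S_m}^{B_{km}}(U^{\otimes m}\otimes\mathrm{sign})=\exp\bigl((u-R)Of\bigr).
\end{equation}

Everything will be expressed through the two series
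$$\alpha=-\tfrac12\log(1-a_1)=\sum_{s\ge1}\frac{a_1^s}{2s},\qquad
\beta=-\tfrac12\log(1+b_1)=\sum_{s\ge1}\frac{(-b_1)^s}{2s}.$$
We first compute
$$T^B=1+\sum_{n\ge1}\ch E(B_n),\qquad T^D=1+\sum_{n\ge2}\ch E(D_n).$$
The traces encoded in $T^B$ go back to \cite{Ha,L2}. What matters for us is the form of the answer.

\begin{proposition}\label{series}
We have
\begin{align*}
T^B&=\exp\bigl((1-R)\alpha+(1+R)\beta\bigr),\\
T^D&=\tfrac12\exp\bigl((1-R)(\alpha-\beta)\bigr)+\tfrac12\exp\bigl((-1-R)(\alpha-\beta)\bigr).
\end{align*}
\end{proposition}

{\bf Proof.} Up to the action of $B_n$, a flat $X$ of either arrangement is obtained by setting $m$ coordinates equal to zero and dividing the others into blocks of equal coordinates, with $m_k$ blocks of size $k$. In type $B$ the number $m$ is arbitrary, and in type $D$ the only restriction is $m\neq1$. The stabiliser of $X$ in $B_n$ and its module $E_X$ are
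\begin{equation}\label{flat}
B_m\times\prod_k\bigl(S_k\times\{\pm I_k\}\bigr)\wr S_{m_k},\qquad
E_X=E(P)\otimes\bigotimes_kE(A_{k-1})^{\otimes m_k},
\end{equation}
where $P=B_m$ or $D_m$. The element $-I_k$ preserves all hyperplanes of $A_{k-1}$, so it acts on $E(A_{k-1})$ by $(-1)^{k-1}$.

Let $\Pi_k$ be the characteristic of the module induced from $E(A_{k-1})$ to $B_k$. An element $g\in\langle d_k\rangle$ of order $l$ has $p_g=a_l^{k/l}$ and $p_{-g}=q_l^{k/l}$, where $q_l=b_l$ for odd $l$ and $q_l=a_l$ for even $l$. The primitive $l$-th roots of unity add up to $\mu(l)$. Hence by Proposition \ref{typeA} and (\ref{ind})
$$\Pi_k=\frac1{2k}\sum_{l|k}\mu(l)\bigl(a_l^{k/l}-(-1)^kq_l^{k/l}\bigr)
=\frac1{2k}\sum_{l|k,\ l\ \mathrm{odd}}\mu(l)\bigl(a_l^{k/l}-(-b_l)^{k/l}\bigr).$$
Writing $k=ls$ and summing, we find $\sum_k\Pi_k=O^{-1}(\alpha-\beta)$. By (\ref{flat}) and (\ref{sym}), the sum over $n$ of the characteristics of $\bigoplus_XE_X$ is therefore
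$$T\cdot\exp\bigl((1+R)(\alpha-\beta)\bigr),$$
with $T=T^B$ or $T^D$ respectively.

By Proposition \ref{chambers} this is also the series of the permutation representations on chambers. In type $B$ these are regular, and the series is $\sum_na_1^n=e^{2\alpha}$. In type $D$ with $n\geq1$ (the arrangement is empty for $n=1$) the group $B_n$ is transitive on chambers, with stabiliser generated by the sign change of one coordinate. The series is then
$$1+\sum_{n\ge1}\frac{a_1^n+a_1^{n-1}b_1}2=\frac12\Bigl(\frac{1+b_1}{1-a_1}+1\Bigr)=\frac{e^{2(\alpha-\beta)}+1}2 .$$
Division by $\exp((1+R)(\alpha-\beta))$ gives both formulae. \qed

\medskip

Now we turn to the induced side. Let $Q_k^B$ and $Q_k^D$ be the characteristics of the $B_k$-modules induced from the characters $\theta^B(c_k)=\zeta_{2k'}$ and $\theta^D(c_k)=-\zeta_{2k}$ of $\langle c_k\rangle$. Put $Q^B=\sum_kQ_k^B$ and $Q^D=\sum_kQ^D_k$.

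\begin{proposition}\label{cycles}
$OQ^B=\alpha+\sum_{i\ge0}\psi_2^i\beta$ \ and \ $OQ^D=\alpha-\beta$.
\end{proposition}

{\bf Proof.} The group $\langle c_k\rangle$ acts freely on the $2k$ signed basis vectors, and a subgroup contains $-I_k$ exactly when its order is even. So an element of odd order $l$ has monomial $a_l^{k/l}$, and an element of order $2l$ has monomial $b_l^{k/l}$. If $\Theta(e)$ denotes the sum of the values of $\theta$ on the elements of order $e$, then by (\ref{ind})
\begin{equation}\label{Qk}
Q_k=\frac1{2k}\sum_{l|k,\ l\ \mathrm{odd}}\Theta(l)\,a_l^{k/l}+\frac1{2k}\sum_{l|k}\Theta(2l)\,b_l^{k/l}.
\end{equation}
Let $\kappa$ be the character $c_k\mapsto-1$. It equals $1$ on the elements of odd order and $(-1)^{k/l}$ on the elements of order $2l$.

The character $\kappa\theta^D$ is faithful. So in type $D$ we have $\Theta(l)=\mu(l)$ for odd $l$, and $\Theta(2l)=(-1)^{k/l}\mu(2l)$ for all $l|k$. Comparing with the previous proof we see that $Q_k^D=\Pi_k$, which gives the second formula.

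The character $\kappa\theta^B$ has order $k'$, so it is trivial on the $2$-part of $\langle c_k\rangle$ and faithful on the odd part. Again $\Theta(l)=\mu(l)$ for odd $l$. For $l=2^id$ with $d$ odd we get $\Theta(2l)=(-1)^{k/l}2^i\mu(d)$, because there are $2^i$ elements of order $2^{i+1}$. Summing (\ref{Qk}) over $k=ls$ gives
$$Q^B=\sum_{d\ \mathrm{odd}}\frac{\mu(d)}d\,\psi_d\alpha+\sum_{i\ge0}\ \sum_{d\ \mathrm{odd}}\frac{\mu(d)}d\,\psi_{2^id}\,\beta,$$
which is the first formula. \qed

\medskip

Comparing the two computations we obtain the key step of the paper.

\begin{proposition}\label{BD}
Let $P=B_n$, $n\ge1$, or $P=D_n$, $n\ge2$. Then as a $B_n$-module
$$E(P)\cong\bigoplus_w\Ind_{C_{B_n}(w)}^{B_n}(\varphi_w),$$
where $w$ runs over the $B_n$-classes of elliptic elements of $P$ and $\varphi_w$ is given by the table in the Introduction.
\end{proposition}

{\bf Proof.} A signed permutation is elliptic when all its cycles are negative. It then lies in $D_n$ if and only if the number of cycles is even. Multiplying the series (\ref{alt}) over all cycle lengths we get
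$$\sum_n\sum_wu^{\#\mathrm{cycles}(w)}\ch\Ind_{C_{B_n}(w)}^{B_n}(\varphi_w)=\exp\bigl((u-R)OQ\bigr),\qquad u=\pm1.$$
Here $w$ runs over all elliptic classes of $B_n$, and $Q=Q^B$ or $Q^D$ according to the row of the table used.

In type $B$ take $u=1$. We have $(1-R)\sum_{i\ge0}\psi_2^i=1+R$, since the coefficient of $\psi_2^i$ on the left is $1-\frac12-\dots-\frac1{2^i}=\frac1{2^i}$. By Proposition \ref{cycles} the exponent is therefore $(1-R)\alpha+(1+R)\beta$, and the series is $T^B$.

In type $D$ we must average over $u=\pm1$. Since $OQ^D=\alpha-\beta$, the result is $T^D$. \qed

\begin{corollary}\label{classical}
Formula (\ref{LS}) holds for $B_n$ and $D_n$ with the characters $\xi_w=\delta_w\varphi_w$ of the Introduction.
\end{corollary}

Indeed, for the flat $X$ in (\ref{flat}) the elements $w$ with $V^w=X$ are the products of an elliptic element of $P$ and one long cycle from each factor $S_k$. By Propositions \ref{typeA} and \ref{BD}, the space $E_X$ is a sum of lines indexed by these elements. The stabiliser of $X$ in $B_n$ permutes the lines according to conjugation, and $C_{B_n}(w)$ acts on the line of $w$ by $\varphi_w$. Transport these lines to all flats by $B_n$ and remove the twist by $\det(V/X)$. The resulting decomposition of the cohomology is $B_n$-equivariant, so in type $D$ it is also $D_n$-equivariant.

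\section*{Parabolic subgroups and their normalisers.}

To pass to arbitrary Coxeter groups we need the top degree decompositions to be compatible with outer symmetries. Let $P$ be a finite Coxeter group in its geometric realisation and $\Gamma$ a group acting on this space by isometries which normalise $P$. A {\it $\Gamma$-splitting} of $A(P)$ is a decomposition into lines
$$A(P)=\bigoplus_{w\in P\ \mathrm{elliptic}}L_w,\qquad gL_w=L_{gwg^{-1}}\quad(g\in\Gamma).$$
It exists if and only if $A(P)$, or equivalently $E(P)$, is a sum of $\Gamma$-modules induced from linear characters of the groups $C_\Gamma(w)$, one for each $\Gamma$-class of elliptic elements.

We quote the following part of \cite[Theorem 1]{BDPR3}.

\begin{proposition}[Bishop, Douglass, Pfeiffer and R\"ohrle]\label{small}
Let $G$ be a finite Coxeter group of rank at most $8$, $P$ a parabolic subgroup and $N(P)$ its normaliser. Then $A(P)$ is a sum of $N(P)$-modules induced from linear characters of the centralisers $C_G(w)$, where $w$ runs over representatives of the elliptic classes of $P$.
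\end{proposition}

We use it only for $P=G$ of type $H_3,H_4,F_4,E_6,E_7,E_8$, and for $P=D_4$ in $G=E_6$.

\begin{proposition}\label{irr}
Let $P$ be an irreducible finite Coxeter group, not of type $F_4$, and let $\Gamma$ be its normaliser in the orthogonal group. Then $A(P)$ has a $\Gamma$-splitting.
\end{proposition}

{\bf Proof.} The group $\Gamma$ is the semidirect product of $P$ and the automorphism group of the Coxeter graph.

For $A_n$, $B_n$ $(n\ge3)$, $H_3$, $H_4$, $E_6$, $E_7$, $E_8$ it is generated by $P$ and $-Id$. The element $-Id$ is central and acts trivially on $A(P)$, so a $P$-splitting suffices. It is provided by Propositions \ref{typeA}, \ref{BD} and \ref{small}. For $D_n$ with $n\ge5$ we have $\Gamma=B_n$, and Proposition \ref{BD} applies.

The group $D_4$ lies in two standard parabolic subgroups of type $D_5$ in $E_6$. Their longest elements normalise it and induce two different transpositions of its graph. Hence the normaliser of $D_4$ in $E_6$ maps onto $\Gamma$. The three elliptic classes of $D_4$ have orders $2$, $4$ and $6$, so they are also $\Gamma$-classes. Proposition \ref{small} now gives a $\Gamma$-splitting.

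For $I_2(m)$ the group $\Gamma$ is generated by a reflection and the rotation $\tau$ through $\pi/m$, which permutes the $m$ mirrors cyclically. The map $\partial$ identifies $A(P)$ with the space of sums $\sum\lambda_H\omega_H$ with $\sum\lambda_H=0$. So $\tau$ has the simple eigenvalues $\zeta_m^j$, $0<j<m$, on $A(P)$. Assign the $j$-th eigenline to the elliptic element $\tau^{2j}$. A reflection inverts $\tau$, so it exchanges $j$ and $m-j$ both for the lines and for the elements. \qed

\medskip

The outer symmetry of $F_4$ will not be needed, for the following reason.

\begin{proposition}\label{F4}
Let $P$ be a parabolic subgroup of type $F_4$ in any Coxeter group. Then every element of its normaliser acts on the span of the roots of $P$ as an element of $P$.
\end{proposition}

{\bf Proof.} We may assume that $P=G_J$ is generated by a set $J$ of simple reflections, with simple roots $\Delta_J$. After multiplication by an element of $P$, our element $g$ satisfies $g\Delta_J=\Delta_J$.

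By a theorem of Deodhar \cite[Proposition 5.5]{De} (see also \cite{BH}), such an element is a product $\nu_t\cdots\nu_1$ of the following kind. There are sets of simple reflections $J=J_1,\dots,J_{t+1}=J$ and simple reflections $s_i\notin J_i$ such that $\nu_i\Delta_{J_i}=\Delta_{J_{i+1}}$, the connected component $K_i$ of $J_i\cup\{s_i\}$ containing $s_i$ generates a finite group, and $\nu_i\in G_{K_i}$.

No connected Coxeter graph of finite type properly contains $F_4$. Hence $K_1=\{s_1\}$, the element $\nu_1$ fixes $\Delta_J$ pointwise, and $J_2=J$. By induction $g$ fixes $\Delta_J$ pointwise. \qed

\section*{General Coxeter groups.}

Let now $G$ be any Coxeter group of finite rank, $V$ the dual of its geometric representation, and $I\subset V$ the interior of the Tits cone. Put
$$\M_G=(I+iV)\setminus\bigcup_HH\otimes\C,$$
where $H$ runs over the mirrors. For finite $G$ we have $I=V$, and this is the space considered before.

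We use the following standard facts \cite{Vi}. The set $I$ is convex and $G$-stable, and the mirrors are locally finite in it. The stabilisers of its points are exactly the finite parabolic subgroups, and each is generated by the reflections it contains.

By a {\it flat} we now mean an intersection of mirrors which meets $I$. Flats $X$ correspond bijectively to finite parabolic subgroups $G_X$, their pointwise stabilisers. The group $G_X$ acts on $V/X$ by its geometric realisation, and we put $A_X=A(G_X)$. The space $V/X$ is dual to the span of the roots of $G_X$, so the normaliser of $G_X$ acts on it by isometries.

An element $w$ of finite order fixes a point of $I$, by averaging, and so lies in a finite parabolic subgroup. It follows that $V^w$ is a flat. The elements of finite order with $V^w=X$ are the elliptic elements of $G_X$.

Brieskorn's decomposition carries over to this setting in the usual way.

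\begin{proposition}\label{brieskorn}
Integration of forms gives an isomorphism of $G$-modules $H_k(\M_G)\cong\bigoplus_{\codim X=k}A_X^*$.
\end{proposition}

{\bf Proof.} Let $p:\M_G\to I$ be the real part. Let $U$ be a convex open set with compact closure in $I$, so that only finitely many mirrors meet $U$.

For a small ball $B$ around $x\in U$, the inclusion of $p^{-1}(B)$ into the complement of the complexified mirrors through $x$ is a homotopy equivalence, by radial rescaling with centre $x$. Hence the stalk of the sheaf $R^kp_*\C$ at $x$ is the sum of the $A_X$ over the flats $X\ni x$ of codimension $k$. If $x\notin X$, each product spanning $A_X$ has a factor $\omega_H$ with $x\notin H$. This factor is exact on $p^{-1}(B)$, so $A_X$ maps to zero in the stalk.

Thus on $U$ the sheaf $R^kp_*\C$ is the direct sum of the constant sheaves $A_X$ supported on the closed convex subsets $X\cap U$. These have no higher cohomology. The Leray spectral sequence shows that restriction of forms gives
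$$H^k(p^{-1}(U))=\bigoplus_{X\cap U\neq\emptyset,\ \codim X=k}A_X,$$
and that the other $A_X$ restrict to zero. Now dualise and take the direct limit over an exhaustion of $I$ by such sets $U$. Equivariance is clear from the definition of the map. \qed

\medskip

We can now prove our main result.

\begin{theorem}\label{main}
Let $G$ be a Coxeter group of finite rank. There are lines $L_w$, indexed by the elements of finite order of $G$, such that
$$A_X=\bigoplus_{V^w=X}L_w,\qquad gL_w=L_{gwg^{-1}}$$
for all flats $X$ and all $g\in G$. If $\xi_w$ is the character of $C(w)$ on $L_w$, then $H_k(\M_G)$ is given by (\ref{inf}). In particular, for every finite Coxeter group and every $k$
$$H^k(\M_G)\cong\bigoplus_{[w]:\ r(w)=k}\Ind_{C(w)}^G(\xi_w).$$
\end{theorem}

{\bf Proof.} Choose one subgroup $P$ in each conjugacy class of irreducible finite parabolic subgroups, and choose an $N(P)$-splitting of $A(P)$. It exists by Proposition \ref{irr}, or by Propositions \ref{small} and \ref{F4} if $P$ has type $F_4$. For elliptic $w\in P$ and $g\in G$ put
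$$L_{gwg^{-1}}=gL_w\subset A(gPg^{-1}).$$
This is well defined. Indeed, an element conjugating one elliptic element of $P$ to another preserves their common fixed space, and so lies in $N(P)$.

For an arbitrary flat $X$ write $G_X=P_1\times\dots\times P_t$, where the irreducible factors $P_i$ are again parabolic. The elliptic elements of $G_X$ are the products $w=w_1\cdots w_t$ of elliptic elements of the factors, and multiplication of forms identifies $A(P_1)\otimes\dots\otimes A(P_t)$ with $A_X$. Put
$$L_w=L_{w_1}\cdots L_{w_t},$$
the empty product being $A_V=\C$. Reordering the factors changes a product of forms only by a sign, so this line depends only on $w$. These lines decompose $A_X$, and $gL_w=L_{gwg^{-1}}$ because this holds for each factor.

The formula for homology follows from Proposition \ref{brieskorn}. For finite $G$ the formula for cohomology follows from $H^k(\M_G)=\bigoplus_{\codim X=k}A_X$. \qed

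\medskip

From now on $G$ is finite. Let $\epsilon$ be its sign character. The twisted action of \cite{FV}, in which the reflections are combined with complex conjugation, gives the modules $H^k_\epsilon(\M_G)=\epsilon^k\otimes H^k(\M_G)$.

Let also $\M_G(\R^N)$, $N\ge2$, be the complement of the subspaces $H\otimes\R^N$ in $V\otimes\R^N$. By the equivariant Goresky--MacPherson formula of Sundaram and Welker \cite{SW}, its cohomology lives in the degrees $k(N-1)$, where it equals $\bigoplus_{\codim X=k}A_X\otimes\det(V/X)^{\otimes N}$. So Theorem \ref{main} also answers the question about these spaces raised at the end of \cite{FV}.

\begin{corollary}
For every finite Coxeter group, with sums over the classes with $r(w)=k$,
$$H^k_\epsilon(\M_G)\cong\bigoplus_{[w]}\Ind_{C(w)}^G(\epsilon^k\xi_w),\qquad
H^{k(N-1)}(\M_G(\R^N))\cong\bigoplus_{[w]}\Ind_{C(w)}^G(\delta_w^N\xi_w).$$
\end{corollary}

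\section*{Special involutions and trivial characters.}

Let $\sigma\in G$ satisfy $\sigma^2=1$. Let $R_1$ and $R_2$ be the sets of roots in its $(-1)$- and $(+1)$-eigenspaces, and $G_1$, $G_2$ the corresponding reflection groups. Following \cite{FV}, $\sigma$ is called {\it special} if every root has a projection to one of the two eigenspaces which is proportional to a root in $R_1$ or $R_2$. We need two facts proved there (Proposition 10 and Corollary 2): $C(\sigma)=G_1\times G_2$ for special $\sigma$, and $\dim H^*(\M_G)^G=|X_G|$.

The lines in Theorem \ref{main} need not be unique, but the next two propositions hold for every choice.

\begin{proposition}\label{refl}
If $X=V^w$ and $s\in G_X$ is a reflection commuting with $w$, then $\xi_w(s)=1$.
\end{proposition}

{\bf Proof.} Passing to $G_X$ and $V/X$, we may assume that $X=0$. Let $H$ be the mirror of $s$. For $a\in A_0$ we have $0=\partial(\omega_Ha)=a-\omega_H\partial a$. So $A_0$ is the sum of the spaces $\omega_HA_Y$ over the one-dimensional flats $Y$, and those with $Y\subset H$ are zero. Weisner's identity for the M\"obius function gives $\dim A_0=\sum_{Y\not\subset H}\dim A_Y$. Hence multiplication by $\omega_H$ is an $s$-equivariant isomorphism
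$$\bigoplus_{\dim Y=1,\ Y\not\subset H}A_Y\ \cong\ A_0.$$

The only $s$-stable line not contained in $H$ is $H^\perp$, and $s$ preserves every hyperplane containing it. Therefore $\tr(s|A_0)=\dim A_{H^\perp}$, understood as $0$ if $H^\perp$ is not a flat. This is the number of $v\in G$ with $V^v=H^\perp$. The map $v\mapsto sv$ is a bijection from these elements to the elliptic elements commuting with $s$.

On the other hand, $\tr(s|A_0)$ is the sum of the numbers $\xi_w(s)=\pm1$ over the same elliptic elements. So all these numbers equal $1$. \qed

\begin{proposition}\label{special}
Let $G$ be finite and irreducible. The character $\xi_w$ is trivial if and only if $w$ is a special involution.
\end{proposition}

{\bf Proof.} Let $\sigma$ be special and $X=V^\sigma$. Then $\xi_\sigma$ is trivial on $G_1=G_X$ by Proposition \ref{refl}. It is trivial on $G_2$ because this group acts trivially on $V/X$. Thus $\xi_\sigma=1$. By Frobenius reciprocity the number of classes with $\xi_w=1$ is $\dim H^*(\M_G)^G=|X_G|$, so there are no others. \qed

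\medskip

{\bf Remark.} The character of the summand of (\ref{FV}) labelled by $\sigma$ is $|C(\sigma)|$ on the class of $\sigma$ and zero elsewhere. In view of Proposition \ref{special}, formula (\ref{FV}) thus becomes the reciprocity law
$$\sum_{w\in C(g)}\xi_w(g)=\sum_{w\in C(g)}\xi_g(w),\qquad g\in G.$$
Indeed, the left side is the trace of $g$ on $H^*(\M_G)$, while the right side is $|C(g)|$ if $\xi_g$ is trivial and $0$ otherwise.

\section*{Regular representation and Solomon's descent algebra.}

For any finite $G$ put $\varphi_w=\delta_w\xi_w$. Since $G$ acts simply transitively on the chambers, Proposition \ref{chambers} and Theorem \ref{main} give
$$\rho\cong\bigoplus_{[w]}\Ind_{C(w)}^G(\varphi_w).$$
The refined conjecture of \cite{DPR1,DPR2} asks in addition for compatibility with the descent algebra.

Let $P=G_J$ be a standard parabolic subgroup. For $K\subset J$ let $x_K\in\C P$ be the sum of the shortest representatives of the cosets in $P/G_K$. Bergeron, Bergeron, Howlett and Taylor \cite[\S7]{BBHT} constructed an idempotent $e_P=\sum_{K\subset J}\lambda_Kx_K$, invariant under the automorphisms of the graph of $P$, such that $\sum_K\lambda_K\Ind_{G_K}^P(1)$ is the characteristic function of the set of elliptic elements. We identify $\C P$ with the span of the chambers of $P$. It is then an $N(P)$-module, and $\C Pe_P$ is a submodule. Its character is the one denoted by $\widetilde{\rho_J}$ in \cite{BDPR3}.

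\begin{corollary}
For every finite Coxeter group $G$ and standard parabolic subgroup $P$ there are isomorphisms of $N(P)$-modules
$$\C Pe_P\ \cong\ E(P)\ \cong\ \bigoplus_w\Ind_{C(w)}^{N(P)}(\varphi_w),$$
where $w$ runs over the elliptic classes of $P$. In other words, Theorem 1 of \cite{BDPR3} holds without any restriction on the rank.
\end{corollary}

{\bf Proof.} Distinct elliptic classes of $P$ are not conjugate in $G$ \cite[\S3.2]{GP}, so the second isomorphism follows from Theorem \ref{main}.

After induction to $G$ the first isomorphism is known (see Brauner \cite{Bra}). We prove it over $N(P)$ by an equivariant form of the trace computation for chamber walks \cite{BHR,Bro}. Work with the arrangement of $P$ in $V/V^P$. For faces $F,F'$ let $FF'$ be the face one enters on moving slightly from a point of $F$ towards a point of $F'$. This product is associative. By Bidigare's description of the descent algebra (see \cite{Bro}), right multiplication by $x_K$ acts on chambers as $C\mapsto\sum_FFC$, where $F$ runs over the faces of type $K$.

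Fix a face $F$ and an element $g\in N(P)$ of order $m$, and consider the map $f(C)=g(FC)$. Then $f^m(C)=F'C$, where $F'=(gF)(g^2F)\cdots(g^mF)$. The span $Z$ of $F'$ is the smallest $g$-stable flat containing $F$. All fixed points of $f$ lie in the $f$-stable set $\{C:F'C=C\}$. This set is in natural bijection with the set of chambers of the hyperplanes containing $Z$. Since $F\subset Z$, the bijection turns $f$ into $g$. So by Proposition \ref{chambers}
$$\#\{C:\ g(FC)=C\}=\sum_{gY=Y,\ Y\supset F}\tr(g|E_Y).$$
Summing over the faces we obtain
$$\tr(g|\C Pe_P)=\sum_{gY=Y}\tr(g|E_Y)\sum_K\lambda_K\,\#\{\text{faces of type $K$ in }Y\}.$$
Each flat $Y$ is the fixed space of some $v\in P$, and the number of faces of type $K$ in $Y$ is the value of the character $\Ind_{G_K}^P(1)$ at $v$. Hence the inner sum is $1$ for $Y=0$ and $0$ otherwise, and the trace equals $\tr(g|E(P))$. \qed

\section*{Concluding remarks.}

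The statement of Theorem \ref{main} is uniform, but its proof depends on the classification of finite Coxeter groups and on computer calculations for the exceptional ones. Also, we obtain the lines $L_w$ from an equality of characters. A geometric construction of them is still missing. It should explain the reciprocity law above, and with it formula (\ref{FV}).

We have not examined whether the splitting for $F_4$ can be made invariant under the symmetry of its graph. If it can, then for finite $G$ the lines may be chosen equivariantly for the whole normaliser of $G$ in the orthogonal group.

For complex reflection groups (\ref{LS}) fails as stated. The cyclic group of order $m>2$ acting on $\C$ has $m-1$ classes with $r(w)=1$, while $H^1(\C^*)$ is one-dimensional. An analogue for these groups would need a different indexing set.

\end{document}
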